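\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\p{\partial}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cW{\mathcal W}
\def\cZ{\mathcal Z}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\ft{\mathfrak t}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\div{\operatorname{div}}

\title[Rotating waves in physical vacuum]{Irrotational rotating waves for the 2-D compressible Euler equations in physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q31, 35R35, 35M10, 35B10, 76H05}
\keywords{physical vacuum, shallow water, rotating waves, transonic flow, small divisors}

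\begin{document}

\begin{abstract}
A gas in a harmonic trap, or a shallow layer of water in a paraboloidal bowl, has a linear surface mode with $l$ crests for every $l$. For $l\le2$ these modes continue to classical exact solutions with affine velocity. We construct exact nonlinear waves with $l\ge3$. They are irrotational, rotate uniformly for all time, and are smooth up to a moving physical vacuum boundary. The result holds for almost every adiabatic exponent $\gamma$ and every $l$. It also holds for triangular waves of the shallow water equations ($\gamma=2$, $l=3$), which have infinitely many exact resonances. In the rotating frame the flow is transonic, with a closed sonic curve. The proof combines a Hardy-type division at the vacuum boundary with a Newton scheme that straightens the characteristics between that boundary and the sonic curve.
\end{abstract}

\maketitle
{\small\tableofcontents}

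\section{Introduction}

\subsection{The Euler equations in a trap and the physical vacuum boundary}
An isentropic gas that occupies a bounded region $D(t)\subset\mathbb R^2$ and lies in a potential $\Phi$ obeys
\begin{subequations}\label{euler}
\begin{alignat}{2}
\rho_t+\div(\rho\mathbf u)&=0&&\text{in }D(t),\\
\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla p&=-\rho\nabla\Phi\quad&&\text{in }D(t),\\
\rho&=0&&\text{on }\p D(t),
\end{alignat}
\end{subequations}
and $\p D(t)$ moves with the fluid. We put $\alpha=1/(\gamma-1)$, where $\gamma>1$, and normalize the pressure as $p=\rho^\gamma/(\alpha+1)$. The enthalpy is then $h=\rho^{1/\alpha}$, and the squared sound speed is $h/\alpha$. The boundary is a \emph{physical vacuum} if $\nabla h$ is bounded and does not vanish there.

Our main concern is the harmonic trap $\Phi=|x|^2/2$. For $\gamma=2$ this is the shallow water system in a paraboloid with a free shoreline. It is also the Thomas--Fermi model of a planar Bose--Einstein condensate, whose flow is irrotational.

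\subsection{The equations in the rotating frame}
We look for potential flows $\mathbf u=\nabla\varphi$ that are steady in a frame rotating with angular velocity $\Omega$. In that frame we allow $\Phi=|x|^2/2+\eps W(x)$; free waves have $\eps=0$. With polar coordinates $(r,\theta)$ and Bernoulli constant $1/2$, the system \eqref{euler} becomes
\begin{equation}\label{main}
\begin{gathered}
F:=h\Delta\varphi+\alpha\,w\cdot\nabla h=0,\qquad w=\nabla\varphi-\Omega x^\perp,\\
h=\tfrac12(1-r^2)-\eps W+\Omega\,\p_\theta\varphi-\tfrac12|\nabla\varphi|^2 .
\end{gathered}
\end{equation}
A \emph{rotating wave} is a triple $(\varphi,D,\Omega)$ such that $\overline D$ is a smooth closed disc, $\varphi\in C^\infty(\overline D)$ solves \eqref{main}, $h>0$ in $D$, and $h=0$, $\nabla h\ne0$ on $\p D$. The kinematic condition $w\cdot\nabla h=0$ on $\p D$ is contained in $F=0$. A rotating wave is a time-periodic classical solution of \eqref{euler} with a physical vacuum boundary.

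The linearization of $F$ in $\varphi$ is
\begin{equation}\label{L}
L\psi=h\Delta\psi+\alpha\nabla h\cdot\nabla\psi-\alpha(w\cdot\nabla)^2\psi-(\Delta\varphi)\,w\cdot\nabla\psi .
\end{equation}
Its principal part is $A=hI-\alpha\,w\otimes w$. Since the sound speed vanishes on $\p D$, the operator is elliptic in a central core and hyperbolic in an annulus around it. It degenerates on both sides of this annulus.

\subsection{The surface modes}
The state of rest is $\varphi=0$, $h=h_0:=(1-r^2)/2$ in the unit disc $B$. Let $e_l=l^{-1}r^l\sin l\theta$. For $\eps=0$ and $\varphi=ae_l$, a direct calculation gives
\begin{equation}\label{cubic}
F=\alpha\big[a(l\Omega^2-1)r^l-(l-1)a^3r^{3l-4}\big]\sin l\theta .
\end{equation}
Thus $e_l$ is a linear wave when $l\Omega^2=1$. For $l=1$ and $l=2$, formula \eqref{cubic} yields exact solutions: a circling disc, and a rotating ellipse with $2\Omega^2=1+a^2$. For $l\ge3$ it does not. We write
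$$b=\prod_{i=l+1}^{2l-2}\frac{i}{i+\alpha}=\frac{\int_Br^{4l-4}h_0^{\alpha-1}\,dx}{\int_Br^{2l}h_0^{\alpha-1}\,dx}.$$

\subsection{The main results}
\begin{theorem}[Free rotating waves]\label{thm1}
Let $\eps=0$, and suppose that either
\begin{itemize}
\item[(i)] $\gamma=2$ and $l=3$, or
\item[(ii)] $\gamma$ lies outside a certain Lebesgue null subset of $(1,\infty)$, and $l\ge3$ is arbitrary.
\end{itemize}
There is a set $\mathcal C\subset(0,1)$, uncountable in every neighborhood of $0$, and for each $a\in\mathcal C$ a rotating wave with $\varphi$ odd and $2\pi/l$-periodic in $\theta$, such that as $a\to0$
\begin{gather*}
\|\varphi-ae_l\|_{C^2(\overline D)}=O(a^3),\qquad l\Omega^2=1+(l-1)b\,a^2+O(a^3),\\
\p D=\{r=1+a\,l^{-1/2}\cos l\theta+O(a^2)\}.
\end{gather*}
Different values of $a$ give waves that are not related by rotation or scaling.
\end{theorem}

\begin{theorem}[Forced rotating waves]\label{thm2}
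Let $\gamma>1$ be arbitrary, and let $W\in C^\infty(\mathbb R^2)$ be even in $x_2$. Every open interval in $(0,\infty)$ contains uncountably many $\Omega_*$ with the following property. For all small $\eps$ there is a rotating wave $(\varphi_\eps,D_\eps,\Omega_\eps)$, and $\|\varphi_\eps\|_{C^2}\to0$, $\Omega_\eps\to\Omega_*$ as $\eps\to0$.
\end{theorem}

\begin{remark}
A characteristic that leaves $\p D$ is reflected at the sonic curve and comes back to $\p D$. This defines a circle map, which is the source of the small divisors. For our waves it is smoothly conjugate to a rotation by a badly approximable angle. The set $\mathcal C$ that we construct is therefore thin. We make no claim about a set of amplitudes of positive measure, or about stability.
\end{remark}

\begin{remark}
The null set in (ii) contains the rational exponents. Case (i) needs a separate calculation, because $e_3$ then resonates with infinitely many other modes, indexed by the solutions of $X^2-15j^2=1$. We do not treat free waves for other rational $\gamma$, or for $\gamma=2$ and $l\ge4$.
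\end{remark}

\subsection{History of prior results}
Local well-posedness in physical vacuum is due to Jang and Masmoudi \cite{JM1,JM2} and to Coutand and Shkoller \cite{CS1,CS2}; see also Ifrim and Tataru \cite{IT}. Global solutions that expand were constructed in \cite{HJ,SS}. For a confined gas, Makino \cite{Ma} and Jang \cite{Ja} obtained radial solutions of the Euler--Poisson system that follow a linear oscillation on long but finite time intervals.

The exact oscillations in a paraboloid found by Ball \cite{Ba} and Thacker \cite{Th} have affine velocity. So do the rotating ellipsoids of Recati, Zambelli and Stringari \cite{RZS}, which continue the quadrupole mode in Stringari's spectrum \cite{St}. If vorticity is allowed, there are explicit shoreline waves of Gerstner type \cite{Co}. We know of no earlier construction, for any $\gamma$, of a non-affine irrotational rotating wave with a physical vacuum boundary.

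Away from vacuum, Temple and Young \cite{TY} study periodic sound waves in one dimension. Ramadan and Walsh \cite{RW} construct steady compressible surface waves, with density bounded below and subsonic flow. Weng, Xin and Yuan \cite{WXY} construct smooth transonic flows that pass through an annulus and cross a closed sonic curve. In our problem the fluid stays in the domain and no boundary data are at our disposal. Morawetz's theorem \cite{Mo} on flow past profiles shows that smooth transonic flows need not survive perturbation.

Several of our tools are borrowed. Division by the defining function of the boundary with a fixed loss of derivatives is the higher-order Hardy inequality of \cite{CS1}, which we use in a $C^s$ form. The role of the return map of the characteristics goes back to John \cite{Jo}. Straightening the principal part before inverting is familiar from standing water waves \cite{IPT}, and badly approximable frequencies were used for semilinear equations in \cite{Bam}. The iteration is Moser's \cite{Mos}, with an approximate inverse as in \cite{Ze} and Alinhac's good unknown \cite{Al}. Lemma \ref{cantor} is in the spirit of Schmidt's game \cite{Sc}.

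\section{Notation and weighted spaces}

\subsection{Norms}
Let $d=1-r^2$. A function on $\overline B$ lifts to a function on the sphere $\{|x|^2+y^2=1\}$ that is even in $y$. We let $|u|_s$ be the $C^s$ norm of the lift, so that a derivative in $d$ at $\p B$ counts twice. The same notation is used on annuli and on $\p B$.

These norms satisfy the usual product, composition and interpolation inequalities. Convolution on the sphere gives smoothing operators $S_R$ that commute with rotations and reflections and satisfy
$$|S_Ru|_s\le CR^{s-t}|u|_t,\qquad |u-S_Ru|_t\le CR^{t-s}|u|_s\qquad(s\ge t).$$
Throughout, $s_0\ge6$ is an integer that measures a loss of derivatives. It is enlarged finitely many times and never depends on $s$.

\subsection{The degree scale}
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(B,d^{\alpha-1}dx)$. The operator
$$\cZ=-d^{1-\alpha}\div(d^\alpha\nabla)-\p_\theta^2$$
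is symmetric and does not raise the degree of a polynomial. It therefore acts as $N(N+2\alpha)$ on the orthogonal polynomials of degree $N$. If $u_N$ are the corresponding components of $u$, put $\|u\|_s^2=\sum(1+N)^{2s}\|u_N\|^2$. The Jackson, Bernstein and Markov inequalities (see \cite{DX}) give
\begin{equation}\label{scales}
\inf_{\deg P\le N}|u-P|_0\le\frac{C_s|u|_s}{(1+N)^{s}},\qquad \|u\|_s\le C_s|u|_{s+1},\qquad |u|_s\le C_s\|u\|_{s+s_0}.
\end{equation}

Let $\cH$ be the subspace of functions that are odd and $2\pi/l$-periodic in $\theta$. For Theorem \ref{thm2} we take $l=1$. This space has an orthonormal basis of \emph{modes} $\psi_{m,N}$, which are orthogonal polynomials of degree $N$ with angular part $\sin m\theta$. Here $m\in\{l,2l,\dots\}$ and $N-m\in\{0,2,4,\dots\}$.

\subsection{The model operator}
Let $\nu$ range over a compact interval $J\subset(1,\infty)$, and define $\Omega_\nu>0$ by $\nu^2=1+2\alpha\Omega_\nu^2$. All constants are uniform in $\nu\in J$. At rest, with $\Omega=\Omega_\nu$, the operator \eqref{L} is
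\begin{equation}\label{Lnu}
L_\nu=-\tfrac12(\cZ+\nu^2\p_\theta^2),\qquad L_\nu\psi_{m,N}=\tfrac12\big(\nu^2m^2-N(N+2\alpha)\big)\psi_{m,N}.
\end{equation}
In the coordinates $(d,\theta)$ its principal part is $A_0=2(1-d)\bar A$, where
$$\bar A=d\,\p_d\otimes\p_d-k\,\p_\theta\otimes\p_\theta,\qquad k=\frac{\nu^2(d_*-d)}{4(1-d)^2},\qquad d_*=1-\nu^{-2}.$$
The supersonic annulus is $\cA=\{0\le d\le d_*\}$. We fix a Seeley extension operator $\operatorname{Ext}$ from $\cA$ to $\overline B$. It acts in the radial variable on polar components, produces functions that vanish near the origin, and is bounded in every $|\cdot|_s$.

\section{A Hardy-type division lemma}

\begin{lemma}\label{hardy}
If $u\in C^\infty(\overline B)$, then $|\nabla u|_s\le C_s|u|_{s+2}$. If also $u=0$ on $\p B$, then $|u/d|_s\le C_s|u|_{s+2}$.
\end{lemma}
\begin{proof}
Near $\p B$ the lift $\tilde u(y,\theta)=u(y^2,\theta)$ is even in $y$. Hence
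$$\p_du=\frac12\int_0^1\tilde u_{yy}(ty,\theta)\,dt,\qquad \frac{u-u|_{d=0}}d=\int_0^1(1-t)\,\tilde u_{yy}(ty,\theta)\,dt,$$
and we differentiate under the integral signs.
\end{proof}

Iterating the first formula shows that a smooth even function of $y$ is a smooth function of $d$.

\section{Two degenerate linear problems}

\subsection{Perturbations of the model operator}
We call an operator \emph{admissible} if it has the form
$$\cW\chi=d^{1-\alpha}\p_i(d^{\alpha-1}E^{ij}\p_j\chi)+v\chi,$$
where $v$ and the symmetric tensor $E$ are smooth on $\overline B$, and $E=0$ on $\cA$. We put $|\cW|_s=|E|_{s+1}+|v|_s$.

\begin{lemma}\label{relbound}
If $\cW$ is admissible, then $\|\cW\chi\|\le C|\cW|_3(\|L_\nu\chi\|+\|\chi\|)$.
\end{lemma}
\begin{proof}
In the subsonic disc, let $\delta$ be the distance to the sonic circle. Near this circle the coefficient of $\p_\theta^2$ in $L_\nu$ is comparable to $\delta$, and that of $\p_r^2$ to $1$. On a box of radial size $\delta$ and angular size $\delta^{3/2}$, the operator $\delta^2L_\nu$ therefore rescales to a uniformly elliptic one. We sum the interior $H^2$ estimates over a cover by such boxes with bounded overlap, and use ordinary ellipticity away from the circle. This bounds $\delta^3\nabla^2\chi$ and $\delta^3\nabla\chi$ in $L^2$ of the subsonic disc by $C(\|L_\nu\chi\|+\|\chi\|)$. Finally, $|E|+|\nabla E|\le C\delta^3|\cW|_3$.
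\end{proof}

Let $\cD$ be a self-adjoint operator with spectrum in $\mathbb Z$ and spectral projections $P_n$. For a bounded operator $T$, put
$$[T]_s=\sum_{i\in\mathbb Z}(1+|i|)^s\Big\|\sum_nP_{n+i}TP_n\Big\|.$$

\begin{lemma}\label{comm}
Suppose that $\cH$ is invariant under $T$ and under functions of $|\cD|$, that $[T]_1\le C$, and that $\|y\|\le K\|(I+T)y\|$ on $\cH$, with $K\ge1$. Let $\varpi=\min(1+|\cD|,R)$, $y\in\cH$ and $f=(I+T)y$. Then, uniformly in $R\geq1$,
$$\|\varpi^sy\|\le C_sK\|\varpi^sf\|+C_s\big(K^{s+1}+K^2[T]_s\big)\|f\|.$$
\end{lemma}
\begin{proof}
We have $|\varpi(n+i)^s-\varpi(n)^s|\le C_s(|i|\varpi(n)^{s-1}+|i|^s)$. Hence
$$\|[\varpi^s,T]y\|\le C_s\big([T]_1\|\varpi^{s-1}y\|+[T]_s\|y\|\big).$$
Apply the hypothesis to $\varpi^sy$, and absorb the term of order $s-1$ by means of $\varpi^{s-1}\le\eta\varpi^s+\eta^{1-s}$, with $\eta$ a small multiple of $1/K$.
\end{proof}

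From now on $K_s$ denotes a constant of the form $C_sK^{p_s}$, nondecreasing in $s$.

\begin{lemma}\label{inverse}
Let $\cW$ be real and admissible, let it preserve $\cH$, and let $|\cW|_7$ be smaller than a fixed constant. Suppose that
\begin{equation}\label{L2}
\|\chi\|\le K\|(L_\nu+\cW)\chi\|\qquad\text{for all smooth }\chi\in\cH .
\end{equation}
Then for every smooth $f\in\cH$ the equation $(L_\nu+\cW)\chi=f$ has a unique smooth solution in $\cH$, and
$$|\chi|_s\le K_s\big(|f|_{s+s_0}+|\cW|_{s+s_0}|f|_{s_0}\big).$$
\end{lemma}
\begin{proof}
By Lemma \ref{relbound} and the Kato--Rellich theorem, $L_\nu+\cW$ is self-adjoint on the domain of $L_\nu$, with the polynomials as a core. So \eqref{L2} gives a unique solution, and $\|(L_\nu+\mathrm i)\chi\|\le CK\|f\|$.

\emph{Tangential derivatives.} Take $\cD=-\mathrm i\p_\theta$, $T=(\cW-\mathrm i)(L_\nu+\mathrm i)^{-1}$ and $y=(L_\nu+\mathrm i)\chi$. Each Fourier component of $\cW$ under rotations is admissible. Thus Lemma \ref{relbound} gives $[T]_s\le C_s(1+|\cW|_{s+5})$. Letting $R\to\infty$ in Lemma \ref{comm}, we find that
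\begin{equation}\label{tang}
\|(1+|\p_\theta|)^s\chi\|\le K_s\big(\|f\|_s+|\cW|_{s+5}\|f\|\big).
\end{equation}

\emph{All derivatives.} By \eqref{Lnu}, $y=(1+\cZ)\chi$ lies in $L^2$ and satisfies
$$(I+T)y=\chi-\nu^2\p_\theta^2\chi-2f,\qquad T=-2\cW(1+\cZ)^{-1}.$$
Now let $\cD$ be the degree $N$. The operators $Y_i=d\,\p_i$ and $Y_i^*=-Y_i+2\alpha x_i$ raise degrees by at most one. Hence $Y_i$ is tridiagonal with respect to $\cD$. Also $\|Y_i\chi\|^2\le\langle\cZ\chi,\chi\rangle$. It follows that $Y_iY_j(1+\cZ)^{-1}$ and $Y_i(1+\cZ)^{-1}$ are bounded and have finitely many nonzero diagonals.

Since $E=0$ near $\p B$, the operator $\cW$ is a combination of $Y_iY_j$, $Y_i$ and $1$ with smooth coefficients. Multiplication by a polynomial of degree less than $|i|$ has no $i$-th diagonal. So \eqref{scales} gives $[T]_s\le C_s|\cW|_{s+3}$, and in particular $\|T\|\le1/2$. We apply Lemma \ref{comm} with $K=2$, and use
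$$(1+m^2)\varpi^s\le\eta(1+N)^2\varpi^s+C_{\eta,s}(1+m)^{s+2}$$
to absorb the terms $\chi$ and $\p_\theta^2\chi$, at the cost of the left side of \eqref{tang}. Letting $R\to\infty$ bounds $\|\chi\|_{s+2}$, and \eqref{scales} completes the proof.
\end{proof}

\subsection{Straightening the characteristics}
For a symmetric contravariant tensor $S$ on $\cA$, define
\begin{equation}\label{Ci}
C_1(S)=\frac{S^{d\theta}-S^{d\theta}|_{d=0}}d,\qquad C_2(S)=k\,\frac{S^{dd}-S^{dd}|_{d=0}}d+S^{\theta\theta}.
\end{equation}
Both vanish on multiples of $\bar A$. Let $X=p\,\p_d+q\,\p_\theta$, with $p=0$ on $\p B$. The Lie derivative $\cL_X\bar A$ has components $p-2dp_d$, $-dq_d+kp_\theta$ and $2kq_\theta-k'p$. For every smooth function $c$ we therefore have
\begin{equation}\label{Ki}
C_i(\cL_X(c\bar A))=c\,\cK_iX,
\end{equation}
where, with $\tau=(k/d)^{1/2}$,
$$\cK_1X=-q_d+\tau^2p_\theta,\qquad \cK_2X=2k\big(q_\theta-\tau^{-1}(\tau p)_d\big).$$

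Put $d=d_*\sin^2\sigma$, with $\sigma\in\mathbb R/\pi\mathbb Z$, and $n=\nu/(2(1-d))$. Then $\tau=n\cot\sigma$ for $0<\sigma<\pi/2$. Let $\mathcal Mf$ be the mean of $f$ with respect to $n^{-1}d\sigma\,d\theta$.

\begin{lemma}\label{conformal}
Suppose that
\begin{equation}\label{dioph}
\dist(m\nu,\mathbb Z)\ge g/m^2\qquad\text{for all }m\ge1,
\end{equation}
where $0<g\le1$. Let $f_1,f_2$ be smooth on $\cA$, with $\mathcal Mf_2=0$. Then there is a smooth vector field $X$ on $\overline B$, tangent to $\p B$, with $\cK_iX=f_i$ on $\cA$ and $|X|_s\le C_sg^{-1}|(f_1,f_2)|_{s+s_0}$. It depends linearly on the data and equivariantly under rotations and reflections.
\end{lemma}
\begin{proof}
On the $(\sigma,\theta)$-torus put $\xi=q+pn\cot\sigma$. The two equations are the odd and even parts in $\sigma$ of
\begin{equation}\label{torus}
\xi_\sigma-\omega(\sigma)\xi_\theta=-d_*\sin2\sigma\,f_1-f_2/n,\qquad\omega=2d_*n\cos^2\sigma .
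\end{equation}
The right side is smooth and has mean zero. Moreover,
\begin{equation}\label{advance}
\int_0^\pi\omega\,d\sigma=2\int_0^{d_*}\tau\,dd=\pi(\nu-1).
\end{equation}
A $\sigma$-dependent shift of $\theta$ replaces $\omega$ by the constant $\nu-1$. By \eqref{dioph} and Fourier series, \eqref{torus} has a unique solution with mean zero, and $\|\xi\|_{C^s}\le C_sg^{-1}|f|_{s+5}$.

Let $q$ be the even part of $\xi$, and let $p$ be $n^{-1}\tan\sigma$ times its odd part. The odd part vanishes at $\sigma=0$ and $\sigma=\pi/2$. Hence $p$ and $q$ are smooth, and even about both points. They are thus smooth functions on $\cA$, and $p=0$ on $\p B$. We have obtained the stated bound away from $d=d_*$, and for tangential derivatives everywhere.

Near the sonic circle write $t=d_*-d$ and $\tau=t^{1/2}\tau_0(t)$, with $\tau_0$ smooth and positive. With $G=\tau_0q_\theta$ and $G_2=f_2/(2d\tau_0)$, the equations read
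$$q_t=f_1-\tau^2p_\theta,\qquad \tau_0p=-t\int_0^1\varsigma^{1/2}G(\varsigma t)\,d\varsigma+\int_0^1\varsigma^{-1/2}G_2(\varsigma t)\,d\varsigma .$$
The $t$-derivative of $t\int_0^1\varsigma^{1/2}G(\varsigma t)\,d\varsigma$ is $G-\frac12\int_0^1\varsigma^{1/2}G(\varsigma t)\,d\varsigma$. So each $t$-derivative of $(p,q)$ can be exchanged for one $\theta$-derivative, and induction gives the bound there as well. Finally, we extend $p$ and $q$ by $\operatorname{Ext}$.
\end{proof}

\section{Solving the nonlinear problem by a Newton scheme}

\subsection{Fixing the domain}
Fix $\nu\in J$. A \emph{state} is a triple $U=(u,\Psi,\Omega)$. Here $u\in\cH$ is smooth, and $\Psi:\overline B\to\mathbb R^2$ is a smooth map near the identity that commutes with the rotation by $2\pi/l$ and with $\theta\mapsto-\theta$. The state represents $D=\Psi(B)$ and $\varphi=u\circ\Psi^{-1}$. We put
$$|U|_s=|u|_s+|\Psi-\mathrm{id}|_s+|\Omega-\Omega_\nu|+|\eps|,$$
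and always assume that $|U|_{s_0}$ is small.

We pull back $h,w,F,A,L$ and the Euclidean metric by $\Psi$, without changing their names. The \emph{residual} of $U$ is
$$\cF(U)=\big(F,\ h|_{\p B},\ C_1(A),\ C_2(A)\big).$$
It vanishes at rest. If $\cF(U)=0$, then $U$ represents a rotating wave.

By Lemma \ref{hardy}, $\cF$ and the quantities built below are \emph{tame}. This means that their $|\cdot|_s$ norms differ from their values at rest by at most $C_s|U|_{s+s_0}$. Their differentials of the first three orders are bounded in any fixed norm, with a fixed loss of derivatives. We write $O(\cF)$ for a term bounded by $C|\cF(U)|_{s_0}$ in a fixed norm, as high as the next step requires.

\subsection{Reduction of the linearized operator}
\begin{lemma}\label{normal}
There are functions $\fc,\fm$ and an admissible operator $\cW$, equal to $1,1,0$ at rest, such that $A=\fc A_0+O(\cF)$ on $\cA$ and
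$$L(\chi/\fm)=\frac{\fc}{\fm}(L_\nu+\cW)\chi+L^\flat\chi .$$
Here $L^\flat$ is a second-order operator with coefficients $O(\cF)$. The construction is tame and commutes with rotations and reflections.
\end{lemma}
\begin{proof}
On $\p B$ we have $h=O(\cF)$, and $\p_dh$ is close to $1/2$. The equation $\alpha w\cdot\nabla h=F-h\Delta\varphi$ then gives $w^d=O(\cF)$ there. Hence $A^{dd}$ and $A^{d\theta}$ are $O(\cF)$ on $\p B$.

On $\cA$, put $\fc=(A^{dd}-A^{dd}|_{d=0})/A_0^{dd}$. By \eqref{Ci}, $A=\fc A_0+O(\cF)$. Extend $\fc$ as $1+\operatorname{Ext}(\fc-1)$. With a radial cutoff $\zeta$ equal to $1$ near $\p B$, define
$$\kappa=\frac{h-\zeta\,h|_{\p B}}{h_0},\qquad E=\frac A\fc-A_0-\operatorname{Ext}\Big[\Big(\frac A\fc-A_0\Big)\Big|_{\cA}\Big].$$
Then $E=0$ on $\cA$. The fields $\tilde h=\kappa h_0$ and $\tilde A=\fc(A_0+E)$ differ from $h$ and $A$ by $O(\cF)$.

Let $\mathbf b=\nabla h+(\Delta\varphi)w$. From \eqref{main} and \eqref{L},
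$$L\psi=\div(A\nabla\psi)+(\alpha-1)\mathbf b\cdot\nabla\psi,\qquad h\mathbf b=A\nabla h+Fw .$$
The vector field $\tilde{\mathbf b}=\tilde A\nabla\tilde h/\tilde h$ is smooth on $\overline B$, because $A_0^{ij}\p_jh_0=h_0\p_ih_0$. By the second identity, $\tilde h(\mathbf b-\tilde{\mathbf b})=O(\cF)$. Lemma \ref{hardy} now gives $\mathbf b-\tilde{\mathbf b}=O(\cF)$.

Thus, up to coefficients $O(\cF)$, the operator $L$ equals
$$\tilde h^{1-\alpha}\div(\tilde h^{\alpha-1}\tilde A\nabla\,\cdot\,)=\frac\fc{\fm^2}\,d^{1-\alpha}\p_i\big(\fm^2d^{\alpha-1}(A_0+E)^{ij}\p_j\,\cdot\,\big),$$
where $\fm^2=\fc\,\kappa^{\alpha-1}\det D\Psi$. Put $L_E=d^{1-\alpha}\p_i(d^{\alpha-1}E^{ij}\p_j\,\cdot\,)$. Applying the last display to $\chi/\fm$ proves the lemma, with
$$\cW=L_E-\fm^{-1}(L_\nu\fm+L_E\fm).\qedhere$$
\end{proof}

\subsection{A theorem on approximate solutions}
\begin{proposition}\label{NM}
There is an integer $M_0$ with the following property. Let constants $c_0>0$ and $C_s$ be given, and let $K$ be large in terms of them. Suppose that $\nu$ satisfies \eqref{dioph} with $g=1/K$. Let $U_*$ be a state with $|U_*|_{s_0}$ sufficiently small and $|U_*|_s\le C_s$ for all $s$, and assume:
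\begin{itemize}
\item[(H1)] $|\cF(U_*)|_0\le K^{-M_0}$;
\item[(H2)] the operator $\cW(U_*)$ satisfies \eqref{L2};
\item[(H3)] there are a variation $V$ of the state and a function $n_*\ge c_0$ on $\cA$ such that $|V|_s\le C_sK$ and $|D\cF(U_*)V+(0,0,0,n_*)|_{s_0}\le K^{-s_0}$.
\end{itemize}
Then there is a smooth state $U$ with $\cF(U)=0$ and $|U-U_*|_{s_0}\le K^{-s_0}$.
\end{proposition}

\begin{proof}
\emph{Step 1: an inverse modulo one direction.} Let $|U-U_*|_{s_0}\le K^{-s_0}$. By Lemma \ref{relbound}, $\cW(U)$ satisfies \eqref{L2} with $2K$ in place of $K$.

Write a variation with $\delta\Omega=0$ as $\delta\Psi=D\Psi\,X$, $\delta u=\psi+X\cdot\nabla u$. Each pulled-back quantity $Q$ then varies by $Q'[\psi]+\cL_XQ$, where $Q'$ is the Eulerian variation. In particular $F'[\psi]=L\psi$.

Let $f=(f_0,f_b,f_1,f_2)$ be data with the symmetries of $\cF$, and put $\bar\fc=2(1-d)\fc$. We make three choices.
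\begin{enumerate}
\item By Lemma \ref{inverse}, take $\psi=\chi/\fm$ with $(L_\nu+\cW)\chi=\fm f_0/\fc$.
\item Take $X^\flat=\zeta\,p^\flat(\theta)\p_d$ with $h'[\psi]+p^\flat\p_dh=f_b$ on $\p B$.
\item Put $\hat f_i=\bar\fc^{-1}\big(f_i-C_i(A'[\psi]+\cL_{X^\flat}A)\big)$ and $\lambda(f)=\mathcal M\hat f_2$. By Lemma \ref{conformal}, take $X^\sharp$ tangent to $\p B$ with $\cK_1X^\sharp=\hat f_1$ and $\cK_2X^\sharp=\hat f_2-\lambda(f)$.
\end{enumerate}
Let $\cR f$ be the variation determined by $\psi$ and $X=X^\flat+X^\sharp$. By \eqref{Ki} and Lemma \ref{normal},
\begin{equation}\label{R}
D\cF(U)\cR f=f-\lambda(f)(0,0,0,\bar\fc)+\text{error}.
\end{equation}
The error consists of $L^\flat\chi$, $X\cdot\nabla F$, $X^\sharp\cdot\nabla h|_{\p B}$ and $C_i(\cL_{X^\sharp}(A-\fc A_0))$. Each is a product of $O(\cF)$ and a term linear in $f$; for the third we use that $X^\sharp$ is tangent to $\p B$. So the error has $|\cdot|_0$ norm at most $K^{s_0}|\cF|_{s_0}|f|_{s_0}$.

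\emph{Step 2: the Newton correction.} For $f=(0,0,0,n_*)$ we have $\psi=0$ and $X^\flat=0$, so that $\lambda(f)=\mathcal M(n_*/\bar\fc)\ge c_0/4$. The functional $\lambda$ is bounded, in a fixed norm, by a fixed power of $K$. After enlarging $s_0$, hypothesis (H3) therefore gives $|\lambda(D\cF(U)V)|\ge c_0/8$. Define
$$\delta U=-\cR\cF-\frac{\lambda(\cF)}{\lambda(D\cF\,V)}\big(V-\cR\,D\cF\,V\big),$$
with everything evaluated at $U$. The multiples of $\bar\fc$ in \eqref{R} cancel. Enlarging $s_0$ for the last time, we obtain
\begin{equation}\label{newton}
\begin{gathered}
|\delta U|_0\le K^{s_0}|\cF|_{s_0},\qquad |\delta U|_s\le K_s(1+|U|_{s+s_0}),\\
|\cF+D\cF\,\delta U|_0\le K^{s_0}|\cF|_{s_0}^2 .
\end{gathered}
\end{equation}

\emph{Step 3: the iteration.} Let $\beta=8s_0+6$ and $S=2\beta+4s_0+2$. Let $R_0=K^{p}$, with $p$ larger than $s_0$ and than the exponent in $K_S$. Set $M_0=p\beta$ and $R_{n+1}=R_n^{3/2}$. Starting from $U_*$, define $U_{n+1}=U_n+S_{R_n}\delta U_n$. We claim that
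$$|\cF(U_n)|_0\le R_n^{-\beta},\qquad 1+|U_n|_S\le R_n^{2s_0+2},\qquad |U_n-U_*|_{s_0}\le K^{-s_0}.$$
These hold for $n=0$. Assume them up to $n$, and write $R=R_n$. Interpolation gives $|\cF(U_n)|_{s_0}\le CR^{s_0-\beta}$. Then \eqref{newton} yields
\begin{gather*}
|S_R\delta U_n|_{s_0}\le R^{2s_0+1-\beta},\qquad |(I-S_R)\delta U_n|_{s_0}\le R^{1-2\beta},\\
1+|U_{n+1}|_S\le R^{s_0+1}(1+|U_n|_S).
\end{gather*}
This gives the second and third claims. By Taylor's formula,
$$|\cF(U_{n+1})|_0\le R^{4s_0+3-2\beta}=R^{-3\beta/2},$$
which is the first.

For any $s$, the inequality $1+|U_{n+1}|_s\le R_n^{s_0+1}(1+|U_n|_s)$ holds once $n$ is large. Hence $|U_{n+1}-U_n|_s=O(R_n^{3s_0+3})$. Since $5s_0+4<\beta$, interpolation shows that $U_n$ converges in $|\cdot|_{s/2}$. The limit is smooth and has zero residual.
\end{proof}

\section{Approximate solutions to every order}

In this section $\eps=0$. Let $\nu_0=(1+2\alpha/l)^{1/2}$, which corresponds to $l\Omega^2=1$. A mode is \emph{resonant} if $L_{\nu_0}$ annihilates it. The mode $\psi_{l,l}$, a multiple of $e_l$, is always resonant.

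\subsection{Arithmetic properties of $\nu_0$}
We shall use the following two properties, for every $\delta>0$:
\begin{itemize}
\item[(D1)] every non-resonant mode satisfies $|\nu_0^2m^2-N(N+2\alpha)|\ge c_\delta m^{-\delta}$;
\item[(D2)] $\nu_0$ is irrational, and its partial quotients $\mathsf a_i$ and denominators $q_i$ satisfy $\mathsf a_{i+1}\le C_\delta q_i^\delta$.
\end{itemize}
Property (D2) implies \eqref{dioph} for $\nu_0$, with some $g>0$.

\emph{Case (ii).} Property (D2) holds for almost every $\alpha$ \cite{Kh}. Next,
$$\nu_0^2m^2-N(N+2\alpha)=(m^2-N^2)+2\alpha(m^2/l-N).$$
For irrational $\alpha$ this vanishes only if $m=N=l$, so $e_l$ is the only resonant mode. For $\alpha$ in a compact set and $m$ large, the expression can be small only if $N\le Cm$. It is then less than $m^{-\delta}$ in modulus on a set of $\alpha$ of measure $O(m^{-2-\delta})$. The Borel--Cantelli lemma gives (D1) almost everywhere. We discard the exceptional $\alpha$, for all $l$.

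\emph{Case (i).} Here $\nu_0^2=5/3$ and $m=3j$. The expression is the integer $15j^2+1-(N+1)^2$. So (D1) and (D2) hold with $\delta=0$. The resonant modes are given by $N+1+j\sqrt{15}=(4+\sqrt{15})^i$, that is, by $j=1,8,63,496,\dots$.

\subsection{The formal solution}
\begin{lemma}\label{formal}
In both cases, $F=0$ has a formal solution
$$\varphi(a)=ae_l+\sum_{n\ge3}a^n\varphi_n,\qquad l\,\Omega(a)^2=1+(l-1)b\,a^2+O(a^3),$$
with polynomials $\varphi_n\in\cH$. For each resonant mode $\psi$ there are a number $\mu(\psi)\ne0$ and a polynomial $\psi(a)=\psi+O(a)$ in $\cH$ such that
\begin{equation}\label{quasi}
L\psi(a)=\mu(\psi)\,a^2\psi+O(a^3).
\end{equation}
\end{lemma}
\begin{proof}
The operator $L$ modulo $a^3$ is determined by the terms displayed in the statement. For the resonant modes other than $e_l$, which occur only in case (i), \eqref{quasi} is proved by a direct calculation in Lemma \ref{shift}.

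By \eqref{cubic} and the definition of $b$, the displayed terms give $F=O(a^3)$, with no $e_l$ component at order $a^3$. Suppose that $F=a^nf+O(a^{n+1})$, with $n\ge3$. Adding $a^n\chi$ to $\varphi$ changes $f$ by $L_{\nu_0}\chi$, and this removes the non-resonant modes of $f$. Adding $c\,a^{n-1}$ to $\Omega^2$ changes $f$ by $c\alpha l^2e_l$, and this removes $e_l$. In case (ii) nothing is left.

In case (i), for $n\le7$, the coefficient of $a^n$ contains only angular frequencies $m\le3n$. So no other resonant mode occurs. For $n\ge8$ we remove each of the finitely many other resonant modes $\psi$ in $f$ by adding a multiple of $a^{n-2}\psi(a)$ to $\varphi$. The nonlinear error is $O(a^{2n-4})=O(a^{n+1})$.

Finally, differentiating $F=0$ in $a$ gives $L\varphi'(a)=-2\alpha l(l-1)b\,a^2e_l+O(a^3)$. This is \eqref{quasi} for $e_l$.
\end{proof}

We next find formal series $\Psi(a)=\mathrm{id}+\sum a^n\Psi_n$ and $\nu(a)=\nu_0+\sum a^n\nu_n$ for which the last three components of $\cF$ vanish on the annulus belonging to $\nu_0$. At order $n$ the unknowns $X=\Psi_n$ and $\nu_n$ enter through
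$$X\cdot\nabla h_0|_{\p B},\qquad C_1(\cL_XA_0),\qquad C_2(\cL_XA_0)+\nu_0\nu_n,$$
because $2(1-d)\p_\nu k=\nu$. We solve these equations as in choices (2) and (3) of the preceding proof, using $\nu_n$ to satisfy the mean value condition. The first-order terms contain only the frequencies $\pm l$, so $\nu_1=0$. The second-order terms contain only $0$ and $\pm2l$.

Truncate all the series after order $M\geq6$, and let $U(a)=(\varphi\circ\Psi,\Psi,\Omega)$, regarded as a state for $\nu=\nu(a)$. The Taylor coefficients of the residual up to order $M$ vanish on the annulus of $\nu_0$. They are therefore flat on its inner circle, which is within $O(a^2)$ of the inner circle for $\nu(a)$. Hence, in every norm,
\begin{equation}\label{approx}
\cF(U(a))=O(a^M),\qquad D\cF(U(a))U'(a)+\nu'(a)\big(0,0,0,\nu+O(a)\big)=O(a^{M-1}).
\end{equation}
The second identity is obtained by differentiating the residual in $a$. In it, $(0,0,0,\nu+O(a))$ is $\p_\nu\cF$.

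\subsection{The resonant diagonal entries}
Let $\cW=\cW(U(a))$, and let $\cW'$ be its Fourier component with frequencies $\pm l$. Since $\cW$ is tame and equivariant, $\cW'=O(a)$. The components with frequencies $0$ and $\pm2l$ are $O(a^2)$, and the rest of $\cW$ is $O(a^3)$.

Let $\psi=\psi_{m,N}$ be resonant, with $am$ small. No mode with frequency $m\pm l$ is resonant, and $L_\nu^{-1}$ is uniformly bounded on these frequencies. Define
$$\Sigma_\psi=\langle(L_\nu+\cW)\psi,\psi\rangle-\langle L_\nu^{-1}\cW'\psi,\cW'\psi\rangle .$$

\begin{lemma}\label{diag}
Uniformly for small $am$,
\begin{equation}\label{diag1}
\Sigma_\psi=\tfrac12\big(\nu(a)^2-\nu_0^2\big)m^2+O(a^2).
\end{equation}
For each fixed $\psi$, we have $\Sigma_\psi=\mu(\psi)a^2+O(a^3)$.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{Lnu}, Lemma \ref{relbound} and $\langle\cW'\psi,\psi\rangle=0$.

For the second, let $\chi=\fm\,\psi(a)\circ\Psi=\psi+O(a)$. By \eqref{quasi} and Lemma \ref{normal}, $(L_\nu+\cW)\chi=\mu a^2\psi+O(a^3)$. The function $\chi'=\psi-L_\nu^{-1}\cW'\psi$ satisfies $(L_\nu+\cW)\chi'=O(a^2)$. By symmetry,
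$$\mu a^2+O(a^3)=\langle\chi,(L_\nu+\cW)\chi'\rangle=\langle\psi,(L_\nu+\cW)\chi'\rangle+O(a^3)=\Sigma_\psi+O(a^3).\qedhere$$
\end{proof}

\subsection{The rotation number moves with the amplitude}
\begin{lemma}\label{twist}
In case (i), $\nu_2\ne0$. In case (ii), $\nu_2\ne0$ after a countable set of $\alpha$ has been discarded.
\end{lemma}
\begin{proof}
\emph{Case (i).} Lemma \ref{diag} shows that $\mu(\psi_{m,N})=\nu_0\nu_2m^2+O(1)$ along the infinite sequence of resonant modes. By Lemma \ref{shift}, $\mu/m^2$ has a negative limit.

\emph{Case (ii).} We compute the return map of the characteristics in two ways. Near the annulus, replace $w$ by $w-F\nabla h/(\alpha|\nabla h|^2)$, so that $\alpha w\cdot\nabla h=-h\Delta\varphi$ holds exactly. Adjust $\Psi$ so that $h=0$ on $\p B$. Both changes are $O(a^M)$. Now $A^{dd}$ and $A^{d\theta}$ are divisible by $d$, and the characteristics have slopes
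$$\frac{d\theta}{dd}=\pm\Big(\frac{k+O(a^M)}d\Big)^{1/2}+O(a^M).$$
By \eqref{advance}, a trip to the sonic curve and back advances $\theta$ by $\pi(\nu(a)-1)+O(a^3)$.

In the physical plane, put $\Theta=h/|w|^2$. Then $w\cdot\nabla\Theta=\kappa_1\Theta$, where $\kappa_1=-\Delta\varphi/\alpha-2w\cdot\nabla\log|w|$. Introduce the Mach angle $\sigma$ by $\Theta=\alpha\sin^2\sigma$, which determines $r$ as a function of $(\sigma,\theta)$. The characteristic direction is $w\cos\sigma+w^\perp\sin\sigma$, and the same trip corresponds to $0\le\sigma\le\pi$. Along it,
\begin{equation}\label{ode}
\frac{d\theta}{d\sigma}=\alpha f,\qquad f=\frac{2\cos\sigma\,(w\cos\sigma+w^\perp\sin\sigma)\cdot\nabla\theta}{w^\perp\cdot\nabla\Theta+\alpha\kappa_1\sin\sigma\cos\sigma}.
\end{equation}
Up to $O(a^3)$ we may compute $f$ from $\varphi=ae_l$ and $l\Omega^2=1+(l-1)ba^2$. Then $f=f_0(\sigma)+af_1+a^2f_2+O(a^3)$, with coefficients that are analytic in $\alpha\in[0,\infty)$. The function $f_1$ has frequencies $\pm l$, the function $f_2$ has frequencies $0,\pm2l$, and $\alpha f_0$ has mean $\nu_0-1$.

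Solve $(\p_\sigma+\alpha f_0\p_\theta)g_1=-\alpha f_1$, and let $\ft(\alpha)$ be the mean of $f_2+f_1\p_\theta g_1$ over the torus. Since $\nu_0$ is irrational, a substitution $\tilde\theta=\theta+ag_1+a^2g_2$ reduces \eqref{ode} to
$$\frac{d\tilde\theta}{d\sigma}=\alpha f_0(\sigma)+\alpha\ft a^2+O(a^3).$$
Comparing the two rotation numbers gives $\nu_2=\alpha\ft$.

The $l$-th Fourier coefficient of $g_1$ in $\theta$ is
$$\hat g_1(\sigma)=\frac{\alpha}{1-e^{\mathrm i\pi l(\nu_0-1)}}\int_0^\pi\exp\Big(\mathrm il\alpha\int_\sigma^{\sigma+t}f_0\Big)\hat f_1(\sigma+t)\,dt .$$
Hence $\ft$ is meromorphic near $[0,\infty)$ and regular at $0$. It suffices to show that $\ft(0)\ne0$.

Let a bar denote the mean in $\sigma$, and $\langle\cdot\rangle_\theta$ the mean in $\theta$. At $\alpha=0$ we have $\p_\theta g_1=-\bar f_1/\bar f_0$. So $\ft(0)=\langle\bar f_2\rangle_\theta-\langle\bar f_1^2\rangle_\theta/\bar f_0$, which is the coefficient of $a^2$ in $1/\langle1/\bar f\rangle_\theta$. Also $b=1$, and $f$ is evaluated on the curve $h=0$, where $w\cdot\nabla h=O(a^3)$ by \eqref{cubic}. Therefore
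$$1/\bar f=-r\,h_r/v^2+O(a^3),\qquad v=ar^{l-1}\cos l\theta-\Omega r .$$
Put $\eta=a\Omega$ and $c=\cos l\theta$. On $h=0$, up to $O(a^3)$,
\begin{align*}
r^2&=1+2\eta c+l\eta^2(2c^2-1),\\
-rh_r&=1-(l-2)\eta c+l(l-2)\eta^2(1-c^2),\\
\Omega^2/v^2&=1+2(l-1)\eta c+\eta^2\big(l+(5l^2-10l+4)c^2\big).
\end{align*}
Multiplying and averaging gives $\langle1/\bar f\rangle_\theta=\Omega^{-2}(1+2l(l-1)\eta^2)=l(1+(l-1)a^2)$, up to $O(a^3)$. Thus $\ft(0)=-(l-1)/l$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{The choice of $\nu$}
A \emph{cylinder} is the closed interval of numbers whose continued fraction begins with a given $[\mathsf a_0;\mathsf a_1,\dots,\mathsf a_i]$. If this fraction has denominator $q$, then the length of the cylinder lies between $1/(2q^2)$ and $1/q^2$.

\begin{lemma}\label{cantor}
Let $I\subset J$ be a cylinder with denominator $q$ and with $\mathsf a_1,\dots,\mathsf a_i\le H$, where $H\ge9$. Let $1\le m_0\le q$. Then uncountably many $\nu\in I$ satisfy
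\begin{align}
\dist(m\nu,\mathbb Z)&\ge\frac1{(H+2)m}&&\text{for all }m\ge1,\label{c1}\\
|\nu^2m^2-N(N+2\alpha)|&\ge g:=(Hq/m_0)^{-C}&&\text{for all }m\ge m_0,\ N\ge1.\label{c2}
\end{align}
The constant $C$ depends only on $\alpha$ and $J$.
\end{lemma}
\begin{proof}
We choose cylinders $I=I_0\supset I_1\supset\cdots$ by appending one of the digits $1,\dots,9$ at each step. Their denominators satisfy $Q_n<Q_{n+1}\le10Q_n$. Every limit point satisfies \eqref{c1}.

For given $(m,N)$, the set where \eqref{c2} fails is an interval of length at most $g/m^2$, which we call an obstacle. It is \emph{born at step $n$} if it meets $I_n$ and $Q_{n-1}<m\le Q_n$; for $n=0$ the range is $m_0\le m\le q$. Fix $\nu'\in I_n$ satisfying \eqref{c1}. An obstacle born at step $n$ has $|\nu'^2m^2-(N+\alpha)^2|\le C$, and hence $|\nu'm-N-\alpha|\le C/m$. By \eqref{c1}, at most $CH$ pairs $(m,N)$ with $m$ in a dyadic interval can satisfy this. So at most $P=CH\log(2q/m_0)$ obstacles are born at any step.

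At step $n$, give the weight $2^t$ to each obstacle that was born at step $n-t$ and still meets $I_n$. We arrange that the total weight is always at most $2P$. If this holds at step $n$, then each such obstacle has $2^t\le2P$ and $m\ge10^{-t-1}Q_nm_0/q$. If the exponent in $g$ is large enough, the obstacle is thus shorter than each of the nine candidates for $I_{n+1}$, and it meets at most two of them.

After doubling, the weights inherited by the nine candidates add up to at most $8P$. So at least two candidates inherit at most $P$, and either can be taken as $I_{n+1}$. This gives uncountably many limit points. None lies in an obstacle, for the weight of that obstacle would be unbounded.
\end{proof}

\begin{lemma}\label{choice}
Assume (D1) and (D2). Each one-sided neighborhood of $\nu_0$ contains uncountably many $\nu$ with the following property, where $t=|\nu-\nu_0|$. There is $m_0>l$, with $tm_0^2\to0$ as $t\to0$, such that \eqref{dioph} holds with $g=t^{1/10}$, and every eigenvalue of $L_\nu$ on $\cH$ has modulus at least $g$, except for those of the resonant modes with $m<m_0$.
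\end{lemma}
\begin{proof}
Let $Q=q_i$ be a large denominator of $\nu_0$. Take the cylinder $[\mathsf a_0;\dots,\mathsf a_i,\mathsf a_{i+1}+1]$. The parity of $i$ decides on which side of $\nu_0$ it lies, and $t\le Q^{-2}$ on it.

Apply Lemma \ref{cantor} with $m_0=Q^{1-\delta}$, $q\le CQ^{1+\delta}$ and $H\le CQ^\delta$. This gives the lower bound $Q^{-C\delta}$ for $m\ge m_0$. For $m<m_0$, the eigenvalues of $L_\nu$ and $L_{\nu_0}$ differ by $O(Q^{-2\delta})$. By (D1), the non-resonant ones are therefore at least $cQ^{-\delta}$ in modulus. For small $\delta$ and large $Q$, both bounds exceed $2Q^{-1/5}\ge2t^{1/10}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Take $M=3(M_0+s_0)+6$ in \eqref{approx}. By Lemma \ref{twist}, $\nu(a)$ is monotone for small $a>0$, and $|\nu(a)-\nu_0|\asymp a^2$. Let $\mathcal C$ be the set of small $a>0$ for which $\nu(a)$ is one of the numbers in Lemma \ref{choice}. For $a\in\mathcal C$ we have $g\asymp a^{1/5}$, and $am_0$ is small.

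We apply Proposition \ref{NM} with $U_*=U(a)$ and $K=a^{-3}$. Hypothesis (H1) follows from \eqref{approx}. So does (H3), with $V=U'(a)/\nu'(a)$.

To verify (H2), let $P$ be the orthogonal projection onto the resonant modes with $m<m_0$, and let $P^\perp=I-P$ on $\cH$. By Lemma \ref{relbound}, $\|\cW P\|\le Ca$ and $\|\cW L_\nu^{-1}P^\perp\|\le Ca/g$. A Neumann series shows that $P^\perp(L_\nu+\cW)P^\perp$ has an inverse $G=L_\nu^{-1}P^\perp+O(a/g^2)$. The Schur complement is therefore
\begin{align*}
\Sigma&=P(L_\nu+\cW)P-P\cW G\cW P\\
&=P(L_\nu+\cW)P-P\cW'L_\nu^{-1}P^\perp\cW'P+O(a^3/g^2).
\end{align*}
The frequencies of distinct resonant modes differ by more than $2l$. Hence $\Sigma$ is the diagonal matrix with entries $\Sigma_\psi$, up to an error $O(a^3/g^2)=o(a^2)$ in operator norm.

By \eqref{diag1} and $\nu_2\ne0$, we have $|\Sigma_\psi|\ge a^2$ once $m$ exceeds a fixed number. For the finitely many remaining modes, $|\Sigma_\psi|\ge ca^2$ by Lemma \ref{diag} and $\mu(\psi)\ne0$. Thus $\|\Sigma^{-1}\|\le Ca^{-2}$. If $(L_\nu+\cW)\chi=f$, then
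$$P\chi=\Sigma^{-1}(Pf-P\cW GP^\perp f),\qquad P^\perp\chi=GP^\perp(f-\cW P\chi).$$
So $\|\chi\|\le Ca^{-2}\|f\|$, which proves (H2).

Proposition \ref{NM} now gives a rotating wave whose state is within $a^{3s_0}$ of $U(a)$. The expansions in the theorem follow from Lemma \ref{formal} and the formula for $h$ in \eqref{main}.

For the exact solution, $A=\fc A_0$ on $\cA$. By \eqref{advance}, its return map is conjugate to the rotation by $\pi(\nu(a)-1)$. This angle is invariant under rotation and scaling of the wave, and it determines $a$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Apply Lemma \ref{cantor} with $m_0=1$ to any cylinder in $(1,\infty)$, and put $\Omega_*=\Omega_\nu$. Then $L_\nu$ has a bounded inverse on $\cH$. Take $U_*=(0,\mathrm{id},\Omega_\nu)$, so that $\cF(U_*)$ and $\cW(U_*)$ are $O(\eps)$. For $V=(0,0,1)$ we have
$$D\cF(U_*)V=(0,0,0,-2\alpha\Omega_\nu)+O(\eps).$$
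For each large $K$, the hypotheses of Proposition \ref{NM} therefore hold when $\eps$ is small enough. We let $K\to\infty$ slowly as $\eps\to0$. \qed

\section{The case $\gamma=2$}

It remains to prove \eqref{quasi} for the higher resonances in case (i). The calculation uses only the terms $\varphi=ae_3+O(a^3)$ and $\Omega^2=\frac13+\frac8{15}a^2+O(a^3)$.

\begin{lemma}\label{shift}
Let $\alpha=1$ and $l=3$, and let $\psi$ be a resonant mode with $m=3j$, $j\ge8$. Then \eqref{quasi} holds with
$$\mu=\frac{6-30j^2}5-\frac{(j^2-1)(7560j^4-1192j^2-128)}{5(1225j^4-665j^2+64)}<0 .$$
In particular, $\mu/j^2\to-1266/175$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Write $z=x_1+\mathrm ix_2$ and $L=L_0+aL_1+a^2L_2+O(a^3)$. Up to $O(a^3)$,
\begin{gather*}
L=\div(h\nabla)+\big(\Omega(z\p_z-\bar z\p_{\bar z})+a(z^2\p_{\bar z}-\bar z^2\p_z)\big)^2,\\
h=h_0+a\Omega\operatorname{Re}z^3-\tfrac12a^2|z|^4 .
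\end{gather*}
Let $[p,q]=z^p\bar z^q$ and $\lambda_{p,q}=(p-q)^2/3-2pq-p-q$. Then
\begin{align*}
L_0[p,q]&=\lambda_{p,q}[p,q]+2pq\,[p-1,q-1],\\
L_1[p,q]&=\tfrac2{\sqrt3}\big(q(2p-q+3)\,[p+2,q-1]+p(2q-p+3)\,[p-1,q+2]\big),\\
L_2[p,q]&=\tfrac8{15}(p-q)^2[p,q]-4(pq+p+q)\,[p+1,q+1]+\cdots,
\end{align*}
where the dots change the frequency by $\pm6$.

The mode $\psi$ is a multiple of the imaginary part of a null vector $\psi_0=[p,q]+\text{(lower terms)}$ of $L_0$. Here $p-q=3j$, and $X=p+q+1$ satisfies $X^2=15j^2+1$. The frequencies $m\pm3$ and $m\pm6$ are not resonant. We can therefore solve
$$L_0\psi_1=-L_1\psi_0,\qquad L_0\psi_2=\mu\psi_0-L_1\psi_1-L_2\psi_0$$
in polynomials, for exactly one $\mu$. Taking imaginary parts gives \eqref{quasi}.

To compute $\mu$, expand the inverse of $L_0$ in the finite Neumann series in its degree-lowering part. This expresses $\mu$ as $\frac8{15}m^2$ plus a sum over the closed paths of order $a^2$ that leave $[p,q]$ and first return at their last step. A path contributes the product of its coefficients, times $-1/\lambda$ for each intermediate monomial. The values of $\lambda$ that we need are
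\begin{gather*}
\lambda_{p+1,q+1}=-2(X+1),\qquad\lambda_{p-1,q-1}=2(X-1),\\
\lambda_+:=\lambda_{p+2,q-1}=15j+7-X,\qquad\lambda_-:=\lambda_{p+1,q-2}=15j+7+X .
\end{gather*}
We have $\lambda_+\lambda_-=6\Delta$, where $\Delta=35j^2+35j+8$.

Two paths use $L_2$ and one lowering step. Since $2pq=3j^2-X+1$, they contribute
$$\frac{(3j^2-X)^2-1}{X-1}-\frac{(3j^2+X)^2-1}{X+1}=\frac{6-54j^2}5 .$$

Six paths use both terms of $L_1$ and one lowering step. Consider the three in which the frequency first increases. Their common factor is $\frac43q(p+1)=2j(j-1)$, and they contribute
\begin{align*}
T(j)=2j(j-1)\bigg[&-\frac{(p+2)(q+1)(2p-q+3)(2q-p-1)}{(X+1)\lambda_+}\\
&+\frac{2(p+2)(q-1)(2p-q+3)(2q-p-2)}{\lambda_+\lambda_-}\\
&+\frac{p(q-1)(2p-q+2)(2q-p-2)}{(X-1)\lambda_-}\bigg].
\end{align*}
Substitute $p=(X-1+3j)/2$, $q=(X-1-3j)/2$ and $X^2=15j^2+1$. The middle term in the bracket becomes
$$-\frac{(3j^2-9j-4)(11j^2+15j+4)}{4\Delta}.$$
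The other two are exchanged by $X\mapsto-X$, and their sum is
$$\frac{165j^5+1425j^4+2339j^3+1319j^2+256j+16}{20j\Delta}.$$
Hence
$$T(j)=\frac{(j^2-1)(1695j^3+1479j^2+320j+16)}{10(35j^2+35j+8)}.$$
The remaining three paths are obtained by exchanging $p$ and $q$, and they contribute $T(-j)$. Altogether,
$$\mu=\frac{24}5j^2+\frac{6-54j^2}5+T(j)+T(-j),$$
which is the stated formula. Both terms in that formula are negative for $j\ge8$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem{Ba} F. K. Ball, Some general theorems concerning the finite motion of a shallow rotating liquid lying on a paraboloid, J. Fluid Mech. 17 (1963), 240--256.
\bibitem{Bam} D. Bambusi, Lyapunov center theorem for some nonlinear PDE's: a simple proof, Ann. Scuola Norm. Sup. Pisa 29 (2000), 823--837.
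\bibitem{Co} A. Constantin, Edge waves along a sloping beach, J. Phys. A 34 (2001), 9723--9731.
\bibitem{CS1} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum, Comm. Pure Appl. Math. 64 (2011), 328--366.
\bibitem{CS2} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal. 206 (2012), 515--616.
\bibitem{DX} F. Dai and Y. Xu, Approximation Theory and Harmonic Analysis on Spheres and Balls, Springer, 2013.
\bibitem{HJ} M. Had\v zi\'c and J. Jang, Expanding large global solutions of the equations of compressible fluid mechanics, Invent. Math. 214 (2018), 1205--1266.
\bibitem{IT} M. Ifrim and D. Tataru, The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach, Ann. Inst. H. Poincar\'e C 41 (2024), 405--495.
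\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, Arch. Ration. Mech. Anal. 177 (2005), 367--478.
\bibitem{Ja} J. Jang, Time-periodic approximations of the Euler--Poisson system near Lane--Emden stars, Anal. PDE 9 (2016), 1043--1078.
\bibitem{JM1} J. Jang and N. Masmoudi, Well-posedness for compressible Euler equations with physical vacuum singularity, Comm. Pure Appl. Math. 62 (2009), 1327--1385.
\bibitem{JM2} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015), 61--111.
\bibitem{Jo} F. John, The Dirichlet problem for a hyperbolic equation, Amer. J. Math. 63 (1941), 141--154.
\bibitem{Kh} A. Ya. Khinchin, Continued Fractions, University of Chicago Press, 1964.
\bibitem{Ma} T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler--Poisson equations, Osaka J. Math. 52 (2015), 545--580.
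\bibitem{Mo} C. S. Morawetz, On the non-existence of continuous transonic flows past profiles I, Comm. Pure Appl. Math. 9 (1956), 45--68.
\bibitem{Mos} J. Moser, A rapidly convergent iteration method and non-linear partial differential equations I, Ann. Scuola Norm. Sup. Pisa 20 (1966), 265--315.
\bibitem{RW} A. Ramadan and S. Walsh, Compressible steady water waves, arXiv:2610.01883.
\bibitem{RZS} A. Recati, F. Zambelli and S. Stringari, Overcritical rotation of a trapped Bose--Einstein condensate, Phys. Rev. Lett. 86 (2001), 377--380.
\bibitem{Sc} W. M. Schmidt, On badly approximable numbers and certain games, Trans. Amer. Math. Soc. 123 (1966), 178--199.
\bibitem{SS} S. Shkoller and T. C. Sideris, Global existence of near-affine solutions to the compressible Euler equations, Arch. Ration. Mech. Anal. 234 (2019), 115--180.
\bibitem{St} S. Stringari, Collective excitations of a trapped Bose-condensed gas, Phys. Rev. Lett. 77 (1996), 2360--2363.
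\bibitem{TY} B. Temple and R. Young, The nonlinear theory of sound, arXiv:2305.15623.
\bibitem{Th} W. C. Thacker, Some exact solutions to the nonlinear shallow-water wave equations, J. Fluid Mech. 107 (1981), 499--508.
\bibitem{WXY} S. Weng, Z. Xin and H. Yuan, On some smooth symmetric transonic flows with nonzero angular velocity and vorticity, arXiv:2101.00450.
\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, Comm. Pure Appl. Math. 28 (1975), 91--140.
\end{thebibliography}

\end{document}
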